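\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Sym}{\mathop{\rm Sym}\nolimits}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defin}{Definition}

\begin{document}
\title{Automata defining simple lattices\\ in products of two trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the random lattices in products of two trees introduced by Lazarovich, Levcovitz and Margolis are virtually simple with probability tending to $1$, as they conjectured. When the degree $m\geq3$ of one of the trees is fixed, we find the limit of this probability.
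\end{abstract}

\section*{Introduction}

A group that acts freely and transitively on the vertices of a product of regular trees of degrees $m$ and $n$, preserving the factors, is called a BMW group of degree $(m,n)$. The name refers to Wise~\cite{Wis}, who found groups of this kind that are not residually finite, and to Burger and Mozes~\cite{BMa,BMb}, who found virtually simple ones and thereby the first finitely presented torsion-free simple groups. Smaller virtually simple examples were given by Rattaggi~\cite{Rat} and by Radu~\cite{Rad}, who reached degree $(4,5)$. We refer to~\cite{Cap} for a survey.

Glasner and Mozes~\cite{GM} observed that presentations of such groups can be read as bireversible automata. This dictionary has been used in both directions, for example in~\cite{BK,CV}. The automaton acts on one of the trees and its dual acts on the other. Savchuk and Vorobets~\cite{SV} used this duality to construct automata generating free products of copies of the group $C_2$ of order $2$. Their argument has two steps. An infinite dual group has distinct level stabilizers, and this forces it to be transitive on the reduced words of each length. Transitivity then spreads any single relation to all words of the same length. The prototype of their automata is the Bellaterra automaton
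\begin{equation}
\label{eqn_bella}
x=(z,y),\qquad y=(y,z),\qquad z=(x,x)\sigma
\end{equation}
over the alphabet $\{0,1\}$, where $\sigma$ exchanges the two letters. Here we apply this argument and this automaton to the question of whether a random BMW group is virtually simple.

The random model is due to Lazarovich, Levcovitz and Margolis~\cite{LLM}. Let $n$ be even and let $\alpha=(\alpha_1,\ldots,\alpha_m)$ be a tuple of perfect matchings of $\{1,\ldots,n\}$, regarded also as involutions without fixed points. We call $\alpha$ \emph{admissible} if no pair $\{k,l\}$ belongs to three of the matchings. In that case the group $\Gamma=\Gamma(\alpha)$ has generators $a_1,\ldots,a_m,b_1,\ldots,b_n$ and relations $a_i^2=b_k^2=1$ together with
\begin{equation}
\label{eqn_pres}
\begin{array}{ll}
a_ib_ka_ib_l=1&\text{if $\{k,l\}$ belongs to $\alpha_i$ only,}\\
a_ib_ka_jb_l=1&\text{if $\{k,l\}$ belongs to $\alpha_i$ and $\alpha_j$, $i\neq j$.}
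\end{array}
\end{equation}
Pairs of the second kind are called \emph{shared}. Let $\Gamma^+$ be the kernel of the homomorphism $\Gamma\to C_2\times C_2$ that sends all $a_i$ to the generator of the first factor and all $b_k$ to the generator of the second. The random group is obtained by choosing the $\alpha_i$ independently and uniformly.

It is proved in~\cite{LLM} that if $n>m^5$ and $m\to\infty$, then with probability tending to $1$ the group $\Gamma$ is irreducible and hereditarily just infinite. Such a group is either residually finite or virtually simple, and it is conjectured in~\cite{LLM} that the second alternative holds with probability tending to $1$. As far as we know, this has remained open. The constructions cited above exclude residual finiteness by building a specially designed piece into the presentation, and a random presentation does not come with such a piece. We prove the conjecture in a wider range and identify the simple subgroup.

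\begin{maintheorem}
\label{thm_A}
Suppose that $m\to\infty$ and $m^3/n\to0$. Then, with probability tending to $1$, the tuple $\alpha$ is admissible and the subgroup $\Gamma^+$ of index $4$ in $\Gamma(\alpha)$ is simple.
\end{maintheorem}

The expected number of pairs lying in three matchings is of order $m^3/n$, so the restriction on $n$ comes from the model itself. For fixed $m$ the answer is governed by the graph $\Lambda$ on $\{1,\ldots,m\}$ in which $i$ and $j$ are adjacent when $\alpha_i$ and $\alpha_j$ share a pair.

\begin{maintheorem}
\label{thm_B}
Fix $m\geq3$ and let $n\to\infty$. With probability tending to $1$, the tuple $\alpha$ is admissible and the following statements hold.
\begin{enumerate}
\item If $\Lambda$ has no edges, then $\Gamma$ is virtually a direct product of two free groups.
\item If $\Lambda$ has an edge but is disconnected, then $\Gamma$ is neither residually finite nor virtually simple.
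\item If $\Lambda$ is connected, then $\Gamma^+$ is simple.
\end{enumerate}
The probability that $\Gamma$ is virtually simple converges to the probability that the Erd\H os--R\'enyi graph with $m$ vertices and edge probability $1-e^{-1/2}$ is connected.
\end{maintheorem}

For $m=3$ the limit is about $0.34$. In particular, virtually simple BMW groups of degree $(3,n)$ exist for all large even $n$.

The main step is to find the Bellaterra automaton inside $\Gamma$, with three of the $b_k$ as states and two long words in the $a_i$ as letters. Since this automaton generates a free product, every quotient of $\Gamma$ in which the three states satisfy an extra relation collapses. For finite quotients the mechanism, a non-separable subgroup with a large centralizer, goes back to~\cite{Wis,BMb}, and Bondarenko and Kivva~\cite{BK} developed a version of it for automata over two letters. For arbitrary quotients we use the transitivity argument of~\cite{SV} and the amenability half of the normal subgroup theorem of~\cite{BMb,BS}, of which we include a short proof. Neither the property~(T) half of that theorem nor the results of~\cite{LLM} are needed.

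The method depends on most of the relations~\eqref{eqn_pres} being of the first kind. It says nothing about the uniform distribution on all BMW presentations of a given degree.

Section~\ref{sec_prelim} fixes notation and states the known results that we use. Section~\ref{sec_criterion} gives a deterministic criterion for the simplicity of $\Gamma^+$. Section~\ref{sec_random} verifies it for random matchings.

\section{Preliminaries}
\label{sec_prelim}

Throughout, $m\geq3$ and $n\geq4$. Elements of $\{1,\ldots,n\}$ are called \emph{letters}, and elements of $\{1,\ldots,m\}$ are called \emph{colors}. Let $\alpha$ be admissible. For a letter $k$ let $\beta_k\in\Sym(m)$ be the product of the disjoint transpositions $(i\,j)$ with $\alpha_i(k)=\alpha_j(k)$. The relations~\eqref{eqn_pres} say that
\begin{equation}
\label{eqn_rel}
a_ib_k=b_{\alpha_i(k)}a_{\beta_k(i)},\qquad b_ka_i=a_{\beta_k(i)}b_{\alpha_i(k)}.
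\end{equation}
They describe an automaton whose state $a_i$ reads the letter $k$, writes $\alpha_i(k)$ and passes to the state $a_{\beta_k(i)}$. Exchanging the roles of the $a_i$ and the $b_k$ gives the \emph{dual automaton}.

Put $G=\langle a_1,\ldots,a_m\rangle$ and $H=\langle b_1,\ldots,b_n\rangle$. The next statement is the basic fact about BMW presentations (see~\cite[Section~4]{Cap} or~\cite{LLM}).

\begin{prop}
\label{prop_structure}
The groups $G$ and $H$ are free products of $m$ and $n$ copies of $C_2$, so their Cayley graphs are regular trees $T_G$ and $T_H$. The Cayley graph of $\Gamma$ is the $1$-skeleton of $T_G\times T_H$, and $\Gamma$ preserves the two factors.
\end{prop}

Thus the vertices of $T_G$ are the cosets $\gamma H$, the vertices of $T_H$ are the cosets $\gamma G$, and $\gamma\mapsto(\gamma H,\gamma G)$ identifies $\Gamma$ with the vertex set of the product. The group $G$ is the stabilizer of the root of $T_H$. Its action on $T_H$ is the action of our automaton on reduced words. Likewise $H$ is the stabilizer of the root of $T_G$ and acts by the dual automaton.

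The permutation group induced by a vertex stabilizer on the neighbors of the vertex is called the \emph{local group}. For $T_H$ it is $\langle\alpha\rangle=\langle\alpha_1,\ldots,\alpha_m\rangle$, and for $T_G$ it is $\langle\beta\rangle=\langle\beta_1,\ldots,\beta_n\rangle$. The orbits of $\langle\beta\rangle$ are the components of $\Lambda$.

In~\eqref{eqn_bella}, the notation $g=(g_0,g_1)\pi$ means that $g(\varepsilon\omega)=\pi(\varepsilon)g_\varepsilon(\omega)$ for $\varepsilon\in\{0,1\}$ and $\omega\in\{0,1\}^*$. The following result is attributed in~\cite{SV} to Muntyan. A proof can be found in~\cite[Section~1.10]{Nek}.

\begin{prop}
\label{prop_bella}
The recursion~\eqref{eqn_bella} defines a faithful action of the group $\langle x,y,z\mid x^2,y^2,z^2\rangle$ on the rooted tree $\{0,1\}^*$.
\end{prop}

We also need a classical fact about random walks (see~\cite{KV}). For a probability measure $\mu$ on a group, a function $f$ is \emph{$\mu$-harmonic} if $f(g)=\sum_sf(gs)\mu(s)$ for all $g$.

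\begin{prop}
\label{prop_liouville}
Let $\mu$ be a symmetric probability measure whose support generates a countable group. If all bounded $\mu$-harmonic functions are constant, then the group is amenable.
\end{prop}

The last preliminary statement concerns finite permutation groups.

\begin{prop}
\label{prop_subnormal}
Let $P$ be $\Sym(2)$, $\Sym(3)$, or a finite $4$-transitive group of degree at least $5$. Then every nontrivial subnormal subgroup of $P$ is transitive.
\end{prop}

\begin{proof}
The first two cases are clear. In the third, $P$ has no regular normal subgroup, so by Burnside's theorem it has a unique minimal normal subgroup $S$, which is nonabelian simple (see~\cite[Sections~4.1 and~7.2]{DM}). The group $S$ is transitive and has trivial centralizer in $P$. Suppose that $S\leq M'\leq P$ and $1\neq M\trianglelefteq M'$. Then $M\cap S\neq1$, since otherwise $M$ would centralize $S$. Hence $S\leq M$. Now descend along a subnormal series.
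\end{proof}

\section{Automata defining simple lattices}
\label{sec_criterion}

In this section $\alpha$ is a fixed admissible tuple. By a tuple of letters we always mean a tuple of distinct letters.

\begin{defin}
The move $(k_1,\ldots,k_d)\mapsto(\alpha_i(k_1),\ldots,\alpha_i(k_d))$ of color $i$ is \emph{clean} if none of the pairs $\{k_c,\alpha_i(k_c)\}$ is shared.
\end{defin}

If a sequence of clean moves leads from $(k_1,\ldots,k_d)$ to $(l_1,\ldots,l_d)$, then by~\eqref{eqn_rel} the corresponding word $u\in G$ satisfies $b_{k_c}u=ub_{l_c}$ for all $c$. We then say that $u$ \emph{carries} the first tuple to the second.

\begin{defin}
The tuple $\alpha$ is \emph{mobile} if $n\geq20$ and there is a set $Z$ of at most $n/10$ letters with the following properties. Every shared pair is contained in $Z$, and any two $7$-tuples of letters, each with at most one entry in $Z$, are joined by a sequence of clean moves.
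\end{defin}

The same then holds for shorter tuples, since they can be extended by letters outside $Z$. Our goal in this section is the following criterion.

\begin{theorem}
\label{thm_criterion}
Suppose that $\alpha$ is mobile, $\langle\alpha\rangle$ is $5$-transitive, and $\langle\beta\rangle=\Sym(m)$. Then $\Gamma^+$ is simple.
\end{theorem}

We prove it through a sequence of lemmas. Up to and including Corollary~\ref{cor_infinite} we assume only that $\alpha$ is mobile and that some pair $\{k,l\}$ is shared, say by $\alpha_i$ and $\alpha_j$.

Choose letters $p,q,r,s\notin Z$ whose eight images under $\alpha_i$ and $\alpha_j$ are distinct and lie outside $Z$. This can be done one letter at a time. Indeed, at least $n-3|Z|\geq14$ letters lie outside $Z$ together with both of their images, the two images of such a letter are different, and the previous choices exclude at most $12$ letters. Put
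\[x=b_p,\qquad y=b_q,\qquad z=b_k,\qquad K=\langle x,y,z\rangle\cong C_2*C_2*C_2.\]
We let $K$ act on $\{0,1\}^*$ from the left by~\eqref{eqn_bella}.

\begin{lemma}
\label{lem_bella}
There are elements $t_0,t_1,v\in G$ such that
\begin{equation}
\label{eqn_t}
\begin{array}{lll}
xt_0=t_0z,\quad&yt_0=t_0y,\quad&zt_0=t_1x,\\
xt_1=t_1y,&yt_1=t_1z,&zt_1=t_0x,
\end{array}
\end{equation}
the element $v$ normalizes $K$, and $w=vt_0^{-1}t_1v^{-1}$ satisfies $w^{-1}b_rw=b_s$.
\end{lemma}

\begin{proof}
By mobility there is $u\in G$ that carries the first of the tuples
\[\begin{array}{l}
(l,\ \alpha_i(p),\ \alpha_i(q),\ \alpha_i(r),\ \alpha_j(p),\ \alpha_j(q),\ \alpha_j(r)),\\
(l,\ \alpha_i(p),\ \alpha_i(q),\ \alpha_i(r),\ \alpha_j(q),\ \alpha_j(p),\ \alpha_j(s))
\end{array}\]
to the second. Put $w_0=a_iua_i$ and $w_1=a_jua_j$. The letters $p,q,r,s$ lie on no shared pair. Hence $w_0$ commutes with $x$, $y$ and $b_r$, whereas
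\[xw_1=w_1y,\qquad yw_1=w_1x,\qquad b_rw_1=w_1b_s.\]
The shared pair gives $b_ka_i=a_jb_l$ and $b_la_i=a_jb_k$. Since $u$ commutes with $b_l$, we get
\[zw_0=b_ka_iua_i=a_jub_la_i=a_jua_jb_k=w_1z,\]
and in the same way $zw_1=w_0z$.

Let $v\in G$ carry $(k,p,q)$ to $(p,k,q)$, so that $zv=vx$, $xv=vz$ and $yv=vy$. Then $t_0=w_0v$ and $t_1=w_1v$ satisfy~\eqref{eqn_t}. Finally, $w=w_0^{-1}w_1$, and so $b_rw=wb_s$.
\end{proof}

\begin{lemma}
\label{lem_collapse}
Let $\theta$ be a homomorphism from $\Gamma$ to some group, and suppose that $\theta$ is not injective on $K$. Then $\theta(b_1)=\cdots=\theta(b_n)$. If $\Lambda$ is connected, then $\Gamma^+\leq\ker\theta$.
\end{lemma}

\begin{proof}
For a binary word $\omega=\varepsilon_1\ldots\varepsilon_d$ put $t_\omega=t_{\varepsilon_1}\cdots t_{\varepsilon_d}$. Comparing~\eqref{eqn_t} with~\eqref{eqn_bella}, we see that
\[g\,t_\omega K=t_{g(\omega)}K\qquad\text{for all $g\in K$ and $\omega\in\{0,1\}^*$.}\]
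Take $1\neq g\in K\cap\ker\theta$. By Proposition~\ref{prop_bella} there is a word $\omega$ with $g(\omega0)=\omega1$. Then $\theta(t_\omega t_0K)=\theta(t_\omega t_1K)$, that is, $\theta(t_0^{-1}t_1)\in\theta(K)$. Since $v$ normalizes $K$, we have $\theta(w)=\theta(h)$ for some $h\in K$. Therefore
\begin{equation}
\label{eqn_conj}
\theta(b_s)=\theta(h^{-1}b_rh).
\end{equation}

Choose a letter $s'\notin Z\cup\{p,q,r,s\}$ and an element $e\in G$ that carries $(k,p,q,r,s)$ to $(k,p,q,r,s')$. It commutes with $h^{-1}b_rh$, so conjugating~\eqref{eqn_conj} by $\theta(e)$ gives $\theta(b_{s'})=\theta(b_s)$. The pair $(s,s')$ can be carried to any pair with at most one entry in $Z$. Hence all of $\theta(b_1),\ldots,\theta(b_n)$ are equal to one element $b$.

The relations~\eqref{eqn_rel} for the letter $p$ show that $b$ commutes with $\theta(G)$. The relations for the shared pairs then show that adjacent colors in $\Lambda$ give generators with equal images. If $\Lambda$ is connected, then $\theta$ factors through $\Gamma/\Gamma^+$.
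\end{proof}

\begin{cor}
\label{cor_infinite}
The group $\Gamma$ is not residually finite. Both the action of $G$ on $T_H$ and the action of $H$ on $T_G$ have infinite image.
\end{cor}

\begin{proof}
Since $K$ is infinite, Lemma~\ref{lem_collapse} shows that every finite quotient kills $b_1b_2\neq1$.

Let $G_0\leq G$ be the kernel of the action of $\Gamma$ on $T_H$. For $g\in G_0$ and $h\in H$, the element $hgh^{-1}$ lies in $G_0$ and represents the vertex $h(gH)$ of $T_G$. So it has the same length as $g$. If $G_0$ has finite index in $G$, then it is finitely generated, and hence it is centralized by a subgroup $H_0$ of finite index in $H$. But then the residually finite group $G_0\times H_0$ has finite index in $\Gamma$, which is impossible. The other case is symmetric.
\end{proof}

From now on we assume all the hypotheses of Theorem~\ref{thm_criterion}. In particular, $\Lambda$ is connected. The next two statements follow the scheme of~\cite{SV}. The parity computation of that paper is replaced by a subnormal series, as in~\cite{BMa}.

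\begin{lemma}
\label{lem_transit}
On each of the trees $T_G$ and $T_H$, and for each $\ell\geq1$, the group $\Gamma$ acts transitively on the non-backtracking paths of length $\ell$.
\end{lemma}

\begin{proof}
Let $T$ be one of the two trees, and let $\Gamma(\xi,\ell)$ be the pointwise stabilizer of the ball of radius $\ell$ about a vertex $\xi$. The case $\ell=1$ holds because the local group is transitive. Assume the statement for some $\ell\geq1$.

If $\Gamma(\xi,\ell)=\Gamma(\xi,\ell+1)$ for one vertex $\xi$, then the same is true for all vertices. Passing from neighbor to neighbor, we find that $\Gamma(\xi,\ell)$ acts trivially on $T$, contrary to Corollary~\ref{cor_infinite}. So there is a non-backtracking path $\xi_0,\ldots,\xi_\ell$ such that $\Gamma(\xi_0,\ell)$ acts nontrivially on the set $\Omega$ of neighbors of $\xi_\ell$ other than $\xi_{\ell-1}$. It suffices to show that the stabilizer of this path is transitive on $\Omega$.

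Let $\Gamma'$ be the subgroup fixing $\xi_{\ell-1}$ and $\xi_\ell$. It induces on $\Omega$ a point stabilizer $P$ of the local group. We have
\[\Gamma(\xi_0,\ell)\trianglelefteq\Gamma(\xi_1,\ell-1)\trianglelefteq\cdots\trianglelefteq\Gamma(\xi_{\ell-1},1)\trianglelefteq\Gamma',\]
because each term contains the preceding one and fixes the center of its ball. Thus $\Gamma(\xi_0,\ell)$ induces a nontrivial subnormal subgroup of $P$. By Proposition~\ref{prop_subnormal} this subgroup is transitive, unless $T=T_G$ and $m=5$.

In the remaining case $P=\Sym(4)$, and every nontrivial subnormal subgroup contains a double transposition. By the induction hypothesis, the stabilizer of the path has index $4^{\ell-1}$ in $\Gamma'$. So its image in $P$ contains a $3$-cycle as well, and is transitive.
\end{proof}

\begin{cor}
\label{cor_faithful}
The group $\Gamma$ acts faithfully on each of the trees $T_G$ and $T_H$.
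\end{cor}

\begin{proof}
Suppose that the kernel $G_0\leq G$ of the action on $T_H$ contains a reduced word $g$ of length $\ell\geq1$. As noted above, $hgh^{-1}\in G_0$ represents the vertex $h(gH)$ for every $h\in H$. By Lemma~\ref{lem_transit}, the group $G_0$ therefore contains all reduced words of length $\ell$. Comparing words that differ only in the last generator, we see that all $a_i$ act on $T_H$ in the same way. Then all $\alpha_i$ coincide, contrary to admissibility.

Similarly, a nontrivial kernel on $T_G$ would force $\beta_1=\cdots=\beta_n$. But $\beta_p=1$ and $\beta_k\neq1$.
\end{proof}

\begin{lemma}
\label{lem_normal}
Every nontrivial normal subgroup of $\Gamma^+$ contains a normal subgroup $N$ of $\Gamma$ that has at most two orbits on the vertices of each of the trees.
\end{lemma}

\begin{proof}
We first show that every nontrivial $M\trianglelefteq\Gamma^+$ meets both $G$ and $H$ nontrivially. Take $1\neq\gamma\in M$. Since $T_G$ is locally finite, $H_0=H\cap\gamma^{-1}H\gamma\cap\Gamma^+$ has finite index in $H$. For $h\in H_0$ we have $\gamma h\gamma^{-1}h^{-1}\in M\cap H$. If $M\cap H=1$, then $\gamma$ centralizes $H_0$, which has finitely many orbits on $T_H$. So $\gamma$ moves the vertices of $T_H$ a bounded distance. It then fixes all ends of $T_H$, and hence all vertices, contrary to Corollary~\ref{cor_faithful}. The argument for $G$ is the same.

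Let $N$ be the intersection of the at most four conjugates of $M$ in $\Gamma$. Each of them meets the nonabelian free group $H\cap\Gamma^+$ in a nontrivial normal subgroup. Finitely many such subgroups have nontrivial intersection, so $N\neq1$.

By the first paragraph and Corollary~\ref{cor_faithful}, the group $N\cap G$ acts nontrivially on $T_H$. So some element of $N$ fixes a vertex of $T_H$ and moves one of its neighbors. Since $N$ is normal in $\Gamma$, at every vertex it induces a nontrivial normal subgroup of the local group. The local group is primitive, so this subgroup is transitive. Thus any two vertices at even distance lie in the same $N$-orbit. The same reasoning applies to $T_G$.
\end{proof}

The next lemma is a special case of the amenability half of the normal subgroup theorem~\cite{BMb,BS}.

\begin{lemma}
\label{lem_amenable}
If $N\trianglelefteq\Gamma$ has finitely many orbits on the vertices of each of the trees, then $\Gamma/N$ is amenable.
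\end{lemma}

\begin{proof}
Write functions on $\Gamma$ as functions $f(\xi,\eta)$ of $\xi\in T_G$ and $\eta\in T_H$. Let $A$ and $B$ be the operators of averaging over the neighbors of $\xi$ and of $\eta$, respectively. They are right convolutions with the uniform measures on $\{a_i\}$ and on $\{b_k\}$. By Proposition~\ref{prop_liouville}, it suffices to show that a bounded $N$-invariant real function $f$ with $\frac12(A+B)f=f$ is constant.

The operators $A$ and $B$ are commuting contractions in the supremum norm. By the binomial formula,
\[\|(A-B)\,2^{-t}(A+B)^t\|\leq2^{1-t}\binom{t}{\lfloor t/2\rfloor}\longrightarrow0.\]
Hence $Af=Bf=f$.

Let $(\eta_t)$ be the simple random walk on $T_H$ starting at the root $\eta_0$. For each $\xi$, the bounded martingale $f(\xi,\eta_t)$ converges almost surely to a limit $F(\xi)$. The random function $F$ is harmonic on $T_G$, and $\E F(\xi)=f(\xi,\eta_0)$. For each $d\geq1$ we have
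\[\sum_t\E\bigl(f(\xi,\eta_{t+d})-f(\xi,\eta_t)\bigr)^2\leq d\,\|f\|^2.\]
Every vertex at distance $d$ from $\eta_t$ equals $\eta_{t+d}$ with conditional probability $n^{-d}$. So, almost surely,
\begin{equation}
\label{eqn_flat}
\max_{{\rm dist}(\eta,\eta_t)\leq d}|f(\xi,\eta)-F(\xi)|\longrightarrow0\qquad\text{for all $\xi$ and $d$.}
\end{equation}

Fix a trajectory satisfying~\eqref{eqn_flat}, and let $h_t\in H$ move $\eta_0$ to $\eta_t$. The $h_t$ fix the root of $T_G$, so a subsequence of them converges pointwise to an automorphism $\kappa$ of $T_G$. The functions $f(h_t\xi,h_t\eta)$ are $N$-invariant, because $N$ is normal. By~\eqref{eqn_flat} they converge along the subsequence to $F(\kappa\xi)$. Thus $F\circ\kappa$ is an $N$-invariant harmonic function on $T_G$. It takes finitely many values, so it is constant by the maximum principle.

Taking expectations, we find that $f(\xi,\eta_0)$ does not depend on $\xi$. Applying this to the translates of $f$ shows that $f(\xi,\eta)$ does not depend on $\xi$ for any $\eta$. By symmetry $f$ is constant.
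\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_criterion}]
Let $M$ be a nontrivial normal subgroup of $\Gamma^+$, and let $N\leq M$ be given by Lemma~\ref{lem_normal}. The group $\Gamma/N$ is amenable by Lemma~\ref{lem_amenable}. Since $K$ contains a nonabelian free group, the map $\Gamma\to\Gamma/N$ is not injective on $K$. Lemma~\ref{lem_collapse} gives $\Gamma^+\leq N\leq M$.
\end{proof}

\section{Random automata defining simple lattices}
\label{sec_random}

Now let $\alpha_1,\ldots,\alpha_m$ be independent uniform perfect matchings. In this section $n\to\infty$ through even values, $m=m(n)\geq3$, and $m^3/n\to0$. We write a.a.s.\ for ``with probability tending to $1$''. Most of the work goes into the following statement.

\begin{theorem}
\label{thm_mobile}
A.a.s.\ the tuple $\alpha$ is admissible and mobile, and $\langle\alpha\rangle$ is $7$-transitive.
\end{theorem}

We will move tuples using three colors only. Let $Y$ be the cubic multigraph formed by $\alpha_1,\alpha_2,\alpha_3$. Let $Y^{(7)}$ be the graph on $7$-tuples of letters whose edges are all moves of colors $1,2,3$, clean or not.

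We first show that $Y^{(7)}$ is an expander. For uniform permutations this is a theorem of Friedman, Joux, Roichman, Stern and Tillich~\cite{FJRST}. We adapt the trace method of~\cite{BrS,FJRST} to matchings.

\begin{lemma}
\label{lem_expander}
There is a constant $\epsilon>0$ such that a.a.s.\ every set $S$ containing at most half of the vertices of $Y^{(7)}$ has at least $\epsilon|S|$ elements with a neighbor outside $S$.
\end{lemma}

\begin{proof}
Let $P$ be the transition matrix of the simple random walk on $Y^{(7)}$, and put $t=\lceil8\log n/\log(9/8)\rceil$. Let $w\in C_2*C_2*C_2$ be a product of $2t$ independent uniform generators, acting on letters through $\alpha_1,\alpha_2,\alpha_3$. Then $\tr P^{2t}$ is the average over $w$ of the number of $7$-tuples fixed by $w$.

If $w\neq1$, its reduced form is $uw'u^{-1}$, where $w'$ is cyclically reduced of even length $\ell\geq2$. Let $C_w$ be the cycle of length $\ell$ with edges colored according to $w'$. Call $w$ \emph{rigid} if $w\neq1$ and $C_w$ has no nontrivial color-preserving automorphism.

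We first bound the probability that $w$ is not rigid. A coloring preserved by a given nontrivial rotation or reflection is determined by $\ell/2+1$ consecutive edges, so there are at most $3\cdot2^{\ell/2}$ such proper colorings. If $|w|=L$, there are at most $2^{(L-\ell)/2}$ choices for $u$. Summing over $\ell$ and over the symmetries, we find that at most $3L^22^{L/2}$ of the $3\cdot2^{L-1}$ elements of even length $L>0$ are not rigid. Given its length, $w$ is uniformly distributed. Each of the $2t$ steps multiplies the expectation of $2^{-|w|/2}$ by at most $2\sqrt2/3$. Hence
\begin{equation}
\label{eqn_rigid}
\Pb(w\text{ is not rigid})\leq8t^2\,\E\,2^{-|w|/2}\leq8t^2(8/9)^t\leq8t^2n^{-8}.
\end{equation}

Now fix a rigid $w$ and a tuple $(k_1,\ldots,k_7)$. Follow the trajectories of $k_1,\ldots,k_7$ under $w'$ in turn, revealing edges of the matchings as they are needed. A step along a new edge ends at a uniform letter from a set of at least $n-14\ell$ letters. Call such a step a \emph{coincidence} if it ends at one of the $k_c$ or at a letter visited earlier. There are at most $14\ell$ such letters and $7\ell$ steps. So the probability of at least eight coincidences is at most $(98\ell^2/(n-14\ell))^8$.

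Suppose that $w'$ fixes the tuple and that there are at most seven coincidences. All degrees in the revealed multigraph are at least $2$. The number of coincidences equals $7$ plus the number of its edges minus the number of its vertices. So this multigraph is a disjoint union of cycles. Each trajectory defines a color-preserving covering of one of these cycles by $C_w$. By rigidity, these coverings are isomorphisms, and different trajectories lie in different cycles. Thus the last step of each trajectory follows a new edge and ends at a prescribed letter. This has probability at most $(n-14\ell)^{-7}$.

Consequently a rigid $w$ fixes on average at most $1+O(t^{16}/n)$ tuples. Together with~\eqref{eqn_rigid} this gives $\E\tr P^{2t}\leq1+O(t^{16}/n)$. Let $\lambda$ be the second largest eigenvalue of $P$. Since $\tr P^{2t}\geq1+\lambda^{2t}$, Markov's inequality shows that a.a.s.\ $\lambda^{2t}\leq n^{-1/2}$. So $\lambda\leq1-2\epsilon$ for a constant $\epsilon>0$. For $S$ as in the statement we get $\langle(I-P)1_S,1_S\rangle\geq\epsilon|S|$. The left side is at most the number of elements of $S$ with a neighbor outside $S$.
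\end{proof}

Next we show that the obstacles to clean moves are far apart. Regard all the matchings together as one multigraph, in which a shared pair is a cycle of length $2$.

\begin{lemma}
\label{lem_sparse}
For each fixed $L$, a.a.s.\ no set of at most $L$ letters that is connected in $Y$ spans two different cycles of this multigraph.
\end{lemma}

\begin{proof}
Such a set of $d$ letters carries a spanning tree with colors in $\{1,2,3\}$ and two further edges of arbitrary colors. There are $O(n^dm^2)$ configurations of this kind. Each has $d+1$ edges and occurs with probability $O(n^{-d-1})$. The total is $O(m^2/n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_mobile}]
The expected number of pairs lying in three matchings is $O(m^3/n)$, so $\alpha$ is a.a.s.\ admissible. Put $R=\lceil7/\epsilon\rceil$, and assume the conclusions of Lemma~\ref{lem_expander} and of Lemma~\ref{lem_sparse} with $L=2R+3$. Then $Y^{(7)}$ is connected, so $\langle\alpha\rangle$ is $7$-transitive.

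Let $D$ be the union of the shared pairs that are edges of $Y$. Let $Z$ consist of the letters on all shared pairs and the letters at distance at most $R$ from $D$ in $Y$. The expected number of shared pairs is $O(m^2)=o(n)$, so a.a.s.\ $|Z|\leq n/10$.

By a \emph{clean walk} we mean a non-backtracking walk in $Y$ along unshared edges. We claim that
\begin{equation}
\label{eqn_far}
\text{no clean walk of length between $1$ and $2R$ has both ends in $D$.}
\end{equation}
Indeed, such a walk and the shared pairs at its ends form a connected set of at most $2R+3$ letters. The first shared pair is a cycle. Moreover, either the walk contains a cycle, or it joins the two letters of that pair, or it ends on another shared pair. Each case gives a second cycle, contrary to Lemma~\ref{lem_sparse}.

Consider the subgraph of $Y^{(7)}$ formed by the clean moves, and let $S$ be a component of it with more than $R$ vertices. Fix $c\in\{1,\ldots,7\}$. Along a shortest path in $S$, the $c$-th entry performs a clean walk. So by~\eqref{eqn_far} the tuples of $S$ whose $c$-th entry lies in $D$ are at mutual distances greater than $2R$ in $S$. The balls of radius $R$ about them in $S$ are disjoint, and each has at least $R+1$ elements. Thus at most $7|S|/(R+1)<\epsilon|S|$ tuples of $S$ have an entry in $D$. Only these tuples can have a neighbor in $Y^{(7)}$ outside $S$. By Lemma~\ref{lem_expander}, the set $S$ contains more than half of all tuples. Hence there is at most one such component.

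It remains to show that a tuple with at most one entry in $Z$ lies in a component with more than $R$ vertices. If all its entries are at distance greater than $R$ from $D$, then all paths of length $R$ from it in $Y^{(7)}$ are clean. The claim then follows because $Y^{(7)}$ is connected.

Otherwise exactly one entry $k$ is within distance $R$ of $D$. We construct a clean walk of length $R$ from $k$ that avoids $D$ after its initial vertex. If $k\in D$, then $k$ lies on only one shared edge of $Y$, by Lemma~\ref{lem_sparse}. So it also lies on an unshared edge of $Y$, which leaves $D$ by~\eqref{eqn_far}. At a letter outside $D$ all three edges of $Y$ are unshared, and by~\eqref{eqn_far} at most one of them leads to $D$. So the walk can always be continued. It does not repeat a letter, because by Lemma~\ref{lem_sparse} a cycle cannot lie that close to a shared pair. The same sequence of colors keeps the other six entries outside $D$. We obtain $R+1$ different tuples in the component.
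\end{proof}

We turn to the graph $\Lambda$ and the second local group. We will use that the expected number of quintuples $(k,i,j,i',j')$ with four distinct colors and
\begin{equation}
\label{eqn_double}
\alpha_i(k)=\alpha_j(k),\qquad\alpha_{i'}(k)=\alpha_{j'}(k)
\end{equation}
is $O(m^4/n)$.

\begin{lemma}
\label{lem_sym}
If $m\to\infty$, then a.a.s.\ $\langle\beta\rangle=\Sym(m)$.
\end{lemma}

\begin{proof}
Let $X$ be the number of pairs that a uniform matching has in a fixed nonempty set of pairs, and let $\mu=\E X$. Then $\E X(X-1)\leq\mu^2(n-1)/(n-3)$, and the second moment inequality gives
\[\Pb(X=0)\leq\frac1{1+\mu}+\frac2{n-3}.\]
Let $I$ and $J$ be disjoint sets of colors with $|I|=d\geq1$. If $\alpha$ is admissible, the matchings with colors in $I$ contain at least $dn/4$ different pairs. Condition on these matchings. The probability that $\alpha$ is admissible and $\Lambda$ has no edge between $I$ and $J$ is then at most $\rho(d)^{|J|}$, where
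\[\rho(d)=\frac4{4+d}+\frac2{n-3}.\]
Treating $d\leq\sqrt m$ and $d>\sqrt m$ separately, we see that
\[\sum_{1\leq d\leq m/2}\binom md\rho(d)^{m/2}\longrightarrow0.\]
Also $3^m\rho(m/5)^{m/5}\to0$. So a.a.s.\ $\Lambda$ is connected, and any two disjoint sets of at least $m/5$ colors are joined by an edge.

Since $m^4/n=o(m)$, a.a.s.\ at least $9m/10$ colors occur in no quintuple~\eqref{eqn_double}. Each edge of $\Lambda$ between such colors gives a transposition among the $\beta_k$. The subgraph induced on these colors has a component $I$ with $|I|>m/2$. Indeed, otherwise its components could be divided into two groups with at least $m/5$ vertices each. Thus the transitive group $\langle\beta\rangle$ contains $\Sym(I)$. The images of $I$ under $\langle\beta\rangle$ all meet $I$ and cover all colors, so the conjugates of $\Sym(I)$ generate $\Sym(m)$.
\end{proof}

\begin{lemma}
\label{lem_poisson}
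Let $m$ be fixed. Then $\Lambda$ converges in distribution to the Erd\H os--R\'enyi graph with edge probability $1-e^{-1/2}$. Moreover, a.a.s.\ $\langle\beta\rangle$ is generated by the transpositions corresponding to the edges of $\Lambda$.
\end{lemma}

\begin{proof}
The second statement holds because a.a.s.\ there is no quintuple~\eqref{eqn_double}.

For the first, let $X_{ij}$ be the number of pairs common to $\alpha_i$ and $\alpha_j$. A joint factorial moment of the $X_{ij}$ of total order $d$ is a sum over lists of $d$ pairs. There are $(1+o(1))(n^2/2)^d$ lists of disjoint pairs, and each contributes $(1+o(1))n^{-2d}$. For any other list, the required colored edges form a multigraph with all degrees at least $2$ and some degree at least $3$. It has more edges than vertices, so these lists contribute $O(1/n)$ in total. The moment therefore tends to $2^{-d}$. Hence the $X_{ij}$ converge to independent Poisson variables of mean $1/2$.
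\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm_A} and~\ref{thm_B}]
Theorem~\ref{thm_A} follows from Theorem~\ref{thm_criterion}, whose hypotheses hold a.a.s.\ by Theorem~\ref{thm_mobile} and Lemma~\ref{lem_sym}.

Let $m$ be fixed, and assume the a.a.s.\ conclusions of Theorem~\ref{thm_mobile} and Lemma~\ref{lem_poisson}. If $\Lambda$ has no edges, then $G$ permutes the $b_k$ by conjugation. So a subgroup of finite index in $G$ centralizes $H$, which gives the first statement of Theorem~\ref{thm_B}. If $\Lambda$ has an edge, then $\Gamma$ is not residually finite by Corollary~\ref{cor_infinite}.

If $\Lambda$ is disconnected, then $\Gamma$ maps onto $C_2*C_2$. To see this, send all $b_k$ to $1$, the $a_i$ from one component to the first generator, and the other $a_i$ to the second. So in this case $\Gamma$ is not virtually simple. If $\Lambda$ is connected, then $\langle\beta\rangle=\Sym(m)$, and $\Gamma^+$ is simple by Theorem~\ref{thm_criterion}. The limiting probability is now given by Lemma~\ref{lem_poisson}.
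\end{proof}

\end{document}
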